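\documentclass{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\title[Vanishing of Shafarevich-Tate groups]{The vanishing of Shafarevich-Tate groups of abelian schemes over curves}
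\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over the function field of a curve over a finitely generated field of characteristic $0$. Sa\"\i di and Tamagawa showed that its Shafarevich-Tate group, defined by the closed points of the curve, is finite when $A$ is isotrivial. We show that this group is zero for every $A$. The base field may be a number field, $A$ may have a constant part, and nothing is assumed about Shafarevich-Tate groups over number fields. More precisely, any finite group of torsors specialises injectively at a single closed point. It follows that the discrete Selmer group is always the Mordell-Weil group, as Sa\"\i di and Tamagawa conjectured.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field finitely generated over $\Q$, and $C$ a smooth, geometrically connected curve over $k$, proper or not, with function field $K$. Let $\cA\to C$ be an abelian scheme with generic fibre $A$. For a closed point $c$ we denote the residue field by $k(c)$, the completion of $K$ by $K_c$, and the fibre of $\cA$ by $\cA_c$. The \emph{Shafarevich-Tate group} studied in [Sa\"\i di-Tamagawa] is
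\[
\Sha(A,C)=\Ker\Bigl(H^1(K,A)\to\prod_cH^1(K_c,A)\Bigr).
\]
Its elements are the torsors which have a point in every closed fibre.

Sa\"\i di and Tamagawa proved that $\Sha(A,C)[N]$ is finite for every $N>0$, and that $\Sha(A,C)$ is finite if $A$ is isotrivial (loc.\ cit., Proposition A and Theorem H). Finiteness was later obtained for constant commutative groups over number fields in [Harari-Szamuely], which also gives tori with nonzero $\Sha$. Constant semi-abelian varieties over global function fields are treated, under some hypotheses, in [Zhang]. Our main result removes the isotriviality hypothesis from Theorem H and replaces finiteness by vanishing.

\begin{Thm}
We have $\Sha(A,C)=0$.
\end{Thm}

Over a complex variety, a torsor which is trivial on every curve is trivial ([Graber et al.\ 1], Corollary 6.1). The arithmetic question, for pencils of curves of genus one, is raised in [Graber et al.\ 2]. For families of curves of higher genus, [Bresciani] uses an analogous statement which follows from the Bombieri-Lang conjecture.

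We deduce Theorem A from a specialisation theorem (cf.\ Theorems 3.2 and 4.2).

\begin{Thm}
Let $\Phi\subset H^1(C,\cA)$ be a {\bf finite} subgroup. Then the map $\Phi\to H^1(k(c),\cA_c)$ is {\bf injective} for infinitely many closed points $c$.
\end{Thm}

Propositions B and C of [Sa\"\i di-Tamagawa] detect cohomology with coefficients in $A[N]$ or $T_lA$ at two closed points. Over a number field, two points also suffice for torsors (cf.\ Corollary 3.3).

\begin{Cor}
Assume that $k$ is a number field. For every $n>0$ and every closed point $c_1$, there is a closed point $c_2$ such that
\[
H^1(C,\cA)[n^\infty]\to H^1(k(c_1),\cA_{c_1})\times H^1(k(c_2),\cA_{c_2})
\]
is {\bf injective}.
\end{Cor}

Theorem A also settles Conjecture E of [Sa\"\i di-Tamagawa] (cf.\ Corollary 4.3).

\begin{Cor}
The $N$-Selmer group, the profinite Selmer group and the discrete Selmer group of $A$ are $A(K)/N$, $A(K)\otimes\widehat\Z$ and $A(K)$, respectively.
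\end{Cor}

The essential case is that of a number field. There are two difficulties. First, every fibre of a nontrivial torsor may have points over all completions. Second, if $A$ has a constant part $A_0$, a torsor may come from a divisible element of the classical Shafarevich-Tate group of $A_0$, and such elements are not known to vanish.

We deal with both by constructing closed points $d$ with prescribed relations in their class groups (Proposition 1.1). These relations attach to each point of $\cA$ over $d$ a cohomology class on the whole curve, in a way which respects Galois actions and norms to $A_0$. Compatibility with norms shows that the constant part of the limiting class is algebraic. For the remaining part we use the following form of Tate's conjecture for divisors (cf.\ Theorem 2.1).

\begin{Thm}
If $k$ is a number field, the map $A(K)\otimes\Q_l\to H^1(C_{\bar k},V_lA)^{G_k}$ is surjective.
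\end{Thm}

For isotrivial $A$ this follows from [Faltings], so the isotrivial case of Theorems A and B over number fields needs only \S1 and \S3. In general we prove Theorem E by an auxiliary function argument. Positive characteristic is not treated in this paper.

Several earlier methods are used. The moving lemma of \S1 adapts the method of [Moret-Bailly], and the relations we impose are modelled on [Wiesend]. Transcendence methods were applied to isogeny theorems in [Chudnovsky-Chudnovsky], [Masser-W\"ustholz] and [Bost]. From the first and the last of these we take the use of arbitrarily large domains in an affine curve. Our zero estimate is of the type of [Philippon], and our determinant is an interpolation determinant in the sense of [Laurent]. The reduction in \S4 follows the specialisation argument of [Andr\'e].

The closed points $d$ are constructed in \S1, and Theorem E is proved in \S2. Number fields are treated in \S3 and general $k$ in \S4.

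\subsection*{Notations}
Cohomology is \'etale or continuous, and $\delta$ denotes a Kummer map. A class in $H^1(C,A[N])$ defines an \emph{$N$-covering} $\pi:X\to\cA$. This is an $\cA$-torsor $X$ together with a twisted form $\pi$ of multiplication by $N$. The \emph{order} of $X$ is its order in $H^1(C,\cA)\subset H^1(K,A)$.

For a finite place $v$ of a number field $k$, we fix a uniformiser $\varpi=\varpi_v$ of $k_v$. For a curve $U$ over $k$ we put $U_v=U\otimes_kk_v$. A \emph{branch} at $v$ of an effective divisor on $U$ is a closed point of its base change to $U_v$. Thus the branches of a closed point $d$ are the finite places of $k(d)$. For a smooth affine curve $U$ with smooth completion $\overline U$, we write $\Cl(U)$ for the group of divisors on $U$ modulo divisors of functions equal to $1$ on $\overline U\setminus U$.

\section{A Specialisation Theorem for Class Groups}

In this section $k$ is a number field, places are finite, and curves over $k$ are smooth and connected but need not be geometrically connected. We fix the following data.
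\begin{itemize}
\item A finite set $S$ of places such that the ring $O$ of $S$-integers is principal, and an even integer $q$ invertible in $O$. Put $m=q^2$.
\item The complement $\cC$ of a nonempty finite \'etale divisor in a smooth projective $O$-curve with geometrically connected fibres. Its generic fibre is $C$.
\item A closed point $c_0$ of $C$ whose closure in $\cC$ is finite \'etale over $O$.
\item A connected Galois \'etale cover $\wt\cC\to\cC$ with group $G$, whose field of constants $\tilde k$ contains $\mu_{2m}$. Its generic fibre is $\wt C$.
\item A finite set $\cT$ of places outside $S$ at which the inverse image of $c_0$ in $\wt C$ splits completely.
\end{itemize}

A closed point of $C_v$, or of a cover of $C_v$, is \emph{good} if $v\notin S$ and its image in $C_v$ extends to an integral point of $\cC$. For a closed point $d$ of $C$ with inverse image $\tilde d\subset\wt C$, let $H^1_{\rm nr}(\tilde d,\Z/m)$ be the group of classes unramified at all good branches.

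A finite \'etale cover of $\wt C$ is \emph{admissible} if it is unramified along the fibres of $\wt\cC$ above places outside $S\cup\cT$, and its ramification indices along the fibres above $\cT$ divide $q$. By Abhyankar's lemma, composita and Galois closures of admissible covers are admissible. Let $\Pi$ be the group of the maximal admissible abelian cover of exponent dividing $m$. It is finite by [Katz-Lang]. By purity,
\[
q\psi\in H^1(\wt\cC,\Z/m)\quad\text{for all }\psi\in\Hom(\Pi,\Z/m).\tag{1.1}
\]

\begin{prop}
There are a closed point $d$ of $C$ and a $G$-equivariant homomorphism $\rho:H^1_{\rm nr}(\tilde d,\Z/m)\to\Hom(\Pi,\Z/m)$ with the following properties.

{\rm (i)} We have $\rho(\psi|_{\tilde d})=\psi$ for all $\psi\in H^1(\wt\cC,\Z/m)$.

{\rm (ii)} Let $v\in\cT$. For each branch $y$ of $c_0$ at $v$, the point $d$ has a $k_v$-rational branch $d_y$ with the same reduction as $y$. All other branches of $d$ at $v$ have ramification index divisible by $q$.

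{\rm (iii)} Let $y$ be as in {\rm (ii)}, and let $\tilde y$, $\tilde d_y$ be lifts of $y$, $d_y$ to $\wt C$ with the same reduction. Then $q\chi(\Fr_{\tilde d_y})=(q\rho(\chi))(\Fr_{\tilde y})$ for all $\chi$.
\end{prop}

First we prove two lemmas. A \emph{parameter} on a residue disc is an isomorphism with the open unit disc.

\begin{lem}
Let $U$ be an affine curve over a $p$-adic field such that $\overline U$ has a smooth proper model, and let $p\nmid N$. Let $z$ be a divisor of degree $0$ on $U$, supported in one residue disc with parameter $\tau$. Let $\varphi$ be the quotient of monic polynomials in $\tau$ with divisor $z$. If $\varphi(e)$ is an $N$th power for every point $e$ of $\overline U\setminus U$ in this disc, then $z\in N\Cl(U)$.
\end{lem}

\begin{proof}
The group $\Cl(U)$ classifies line bundles on $\overline U$ trivialised on $\overline U\setminus U$. Consider line bundles on the model equipped with a trivialisation on the special fibre and with compatible trivialisations over the rings of integers of the points $e\in\overline U\setminus U$. They form a pro-$p$ group, whose image in $\Cl(U)$ is therefore $N$-divisible.

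Since $z$ reduces to $0$, the canonical section trivialises $\cO(z)$ on the special fibre. It gives a compatible trivialisation at each $e$ outside the disc, and after division by $\varphi(e)$ at each $e$ in the disc. So the class of $z$ differs from an $N$-divisible class by the image of $(\varphi(e))_e$.
\end{proof}

We shall use Runge's theorem in the following form ([Raynaud], 3.5). Let $\Delta$ be a finite disjoint union of closed discs inside residue discs of a proper curve with good reduction. Let $b$ be an ample effective divisor disjoint from $\Delta$. Then the functions regular outside $b$ are dense in $\cO(\Delta)$. The same follows for sections of coherent sheaves.

\begin{lem}
Let $U$ be an affine curve over $k$, and $U'\to U$ a finite \'etale cover of degree dividing $N$. Let $\Delta$ be a union of discs as above, at finitely many places. Let $z$ be an effective divisor on $U$, possibly zero. For each $v$ let $z_v$ be an effective divisor on $U_v$ with $z-z_v\in N\Cl(U_v)$, and assume $z_v=z$ for almost all $v$. Fix an integral model of $U$. Then for every sufficiently large finite set $P$ of places there is a closed point $d$ of $U$ such that:

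{\rm (i)} $d$ is integral outside $P$;

{\rm (ii)} for $v\in P$ we have $d\otimes k_v=z'_v+z''_v$, where $z'_v$ is as close to $z_v$ as we wish, and every point of $z''_v$ lies outside $\Delta$ and lifts to $U'$ over its residue field.

Moreover, we may require that a given connected \'etale cover of $U$ stay connected over $d$, and that a given nonconstant map $U\to C$ send $d$ isomorphically to a point outside a given finite set.
\end{lem}

\begin{proof}
Put $E=\overline U\setminus U$, and choose a closed point $b$ of $U$ with no branch in $\Delta$. Take $P$ to contain the places of $\Delta$ and those with $z_v\neq z$. Take it also so large that, outside $P$, the model of $U$ is the complement of $E$ in a smooth model of $\overline U$, and $z$, $b$ are integral.

Let $v\in P$, and write $z-z_v=Nw_v$ in $\Cl(U_v)$. By Runge's theorem, $\cO(w_v)$ has a section over $\overline U_v\setminus b$ which equals $1$ on $E$ and has no zero on $\Delta$. Hence for large $i$ the class $w_v+ib$ contains an effective divisor avoiding $\Delta$. Pull this divisor back to $U'_v$, multiply it by $N/\deg(U'/U)$, and move it slightly within its class in $\Cl(U'_v)$. For large $i$ and a general move, its direct image $w'_v$ is reduced and disjoint from $z_v$ and $\Delta$. As $w'_v$ is reduced, each of its points lifts to $U'$ over its residue field. Fix one large $i$ for all $v\in P$. Then
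\[
z_v+w'_v=z+iNb+\dv(1+\psi_v),\qquad\psi_v\in H^0(\overline U,\cO(z+iNb-E))\otimes k_v.
\]

By strong approximation there is a global section $\psi$, integral outside $P$ and close to all the $\psi_v$. Put $d=z+iNb+\dv(1+\psi)$. Then (i) holds because $1+\psi$ equals $1$ on the closure of $E$, and (ii) holds by continuity of roots.

The possible $\psi$ contain a translate of a lattice, so we may avoid any thin set ([Serre], 13.1). The universal divisor is an affine space bundle over $U$. Hence it is irreducible, and so is its pull-back to any connected \'etale cover of $U$. Finally, for large $i$ a general member is reduced, and its geometric points have distinct images in $C$ avoiding the given finite set.
\end{proof}

\begin{proof}[Proof of Proposition 1.1]
We choose a presentation of $\Pi$ by Frobenius elements, realise each relation on separate closed points, and then join these points into one.

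\smallskip
\emph{Step 1. The relations.} For $x\in\wt C(k_v)$, let $[x]\in\Pi$ be the image of $\varpi_v$ under local reciprocity at $x$. This is locally constant in $x$, and it is $\Fr_x$ if $x$ is good and $v\notin\cT$.

By Chebotarev's theorem there is a finite set $Y_0$ of good points $y\in C(k_v)$, at distinct places $v\notin\cT$ and split in $\wt C$, such that the set $\wt Y_0$ of their lifts maps onto $\Pi$. Choose generators of the kernel of $(\Z/m)[\wt Y_0]\to\Pi$, and write each as a sum of points, with repetitions allowed.

Let $Y_1$ be the set of branches of $c_0$ at places of $\cT$. For $y\in Y_0\cup Y_1$ choose a parameter $\tau$ on its residue disc with $\tau(y)=0$, and put
\[
\Delta_y=\{|\tau|\le|\varpi|^2\}.
\]
The inverse image of $\Delta_y$ in $\wt C$ consists of $|G|$ copies of it, which we call \emph{sheets}. For a lift $\tilde y$ of $y$, let $\tilde y^*$ be the point of its residue disc with $\tau=\varpi$. For each $y\in Y_1$ choose one lift $\tilde y$ and a point $x\in\wt Y_0$ with $[\tilde y^*]+[x]=0$, and add $\tilde y^*+x$ to our list. Denote the whole list by $R_1,\dots,R_r$, and put $N=m^{r|G|+1}$.

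For $y\in Y_0$, number by $i=1,2,\dots$ all occurrences of lifts of $y$ in the list. Replace the $i$th by the point of its residue disc with $\tau=\varpi^{m(i+1)}$. The sums $R_j$ still vanish in $\Pi$. The points which now occur in them are called \emph{marked}. The \emph{companion} of a marked point in the residue disc of $\tilde y$ is $\tilde y^*$ if $y\in Y_0$, and $\tilde y$ if $y\in Y_1$.

\smallskip
\emph{Step 2. An auxiliary cover.} Let $a\in O$ generate the product of the primes in $\cT$. Choose $\tilde c_0\in\wt C$ above $c_0$, and put $k_1=k(\tilde c_0)(a^{1/q})$ and $U_1=\wt C\otimes_{\tilde k}k_1$. Use $\tilde c_0\in U_1(k_1)$ to map $U_1$ to its generalised Jacobian, and pull back multiplication by $N$. By Abhyankar's lemma $\wt\cC$ has a smooth compactification with \'etale boundary. So the generalised Jacobian has a semi-abelian model of constant toric rank outside $S$, and the resulting cover of $\wt C$ is admissible.

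Let $C^\sharp\to\wt C$ be a connected admissible Galois cover which dominates this cover, and whose constants contain the maximal abelian extension of $k_1$ of exponent dividing $m$ unramified outside $S$.

\smallskip
\emph{Step 3. Each relation, up to one extra prime.} For each $j$ apply Lemma 1.3 to $U=\wt C$, to the cover given by a $q$th root of $a$, to the union of the sheets, and to $z=0$. Take for $z_v$ the sum of the marked points of $R_j$ at $v$, plus $N-1$ times their companions. Lemma 1.2 gives $z_v\in N\Cl(U_v)$. We obtain closed points $e_j$ of $\wt C$ over which $C^\sharp$ is connected, and which map isomorphically to distinct points of $C\setminus\{c_0\}$. The branches of $e_j$ approximating marked points are again called marked.

Put $F=k(e_j)$. Let $W$ consist of the places of $F$ which are not good or lie above $\cT$. Let $F_W$ be the maximal abelian extension of exponent dividing $m$ unramified outside $W$, and $F^\sharp$ the field of the fibre of $C^\sharp$ over $e_j$. Let $\xi$ be the id\`ele equal to $\varpi$ at the marked branches and $1$ elsewhere. The field $F_W\cap F^\sharp$ is the fibre of an abelian subcover of $C^\sharp$, whose group is a quotient of $\Pi$. Since $R_j$ vanishes in $\Pi$, the Artin symbol of $\xi$ is trivial on this field.

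Hence there are infinitely many branches $w_j$ of $e_j$, rational over $k_v$, which split in $F^\sharp$ and whose Frobenius in $F_W$ is the symbol of $\xi^{-1}$. By class field theory there is $f_j\in F^\times$ such that:
\begin{itemize}
\item its valuation modulo $m$ is $1$ at $w_j$ and at the marked branches, and $0$ elsewhere;
\item it is an $m$th power at every unmarked place in $W$.
\end{itemize}
Choose the $w_j$ at new and distinct places of $k$, at which the closures in $\cC$ of $c_0$ and of the images of $e_1,\dots,e_r$ are finite, \'etale and disjoint. Let $Y_2$ be the set of images of the $w_j$ in $C$. For $y\in Y_2$ choose a parameter with $\tau(y)=\varpi^{2m}$, and define $\Delta_y$ as before.

\smallskip
\emph{Step 4. A point which cancels the extra prime.} Let $x_j$ be the point of the residue disc of $w_j$ with $\tau=\varpi^{3m}$. It splits in $C^\sharp$. Lift it to $U_1$, above a place $\mathfrak p$ of $k_1$. By the choice of $C^\sharp$, the class $x_j-\tilde c_0$ is divisible by $N$ at $\mathfrak p$. For the same reason there is $b_j\in k_1^\times$ which is an $m$th power above $S$ and whose valuation modulo $m$ is $-1$ at $\mathfrak p$ and $0$ elsewhere.

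Apply Lemma 1.3 to $U_1$, to the cover given by an $m$th root of $b_j$, to the inverse images of all the $\Delta_y$, and to $z=\tilde c_0\in U_1(k_1)$. To define the $z_v$, replace the branch of $z$ at $\mathfrak p$ by $x_j$. Replace any other branch lying above some $\Delta_y$ by the point of its residue disc with $\tau=\varpi$, which is allowed by Lemma 1.2. We obtain closed points $e'_j$ which map isomorphically to new and distinct points of $C$, and we regard them as points of $\wt C$. The only branch of $e'_j$ above any $\Delta_y$ is the one near $x_j$.

\smallskip
\emph{Step 5. Joining the points.} Let $D\subset C$ be the sum of $c_0$ and the images of all $e_j$ and $e'_j$, and let $\wt D$ be its inverse image in $\wt C$. Define a function $g_j$ on $\wt D$ to be $f_j$ on $e_j$, $b_j$ on $e'_j$, and $1$ elsewhere.

Suppose that $r$ units are given on the fibre of $\wt C$ over a closed point $p$ of $C_v$. We call $p$ \emph{harmless} for them if both of the following hold.
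\begin{itemize}
\item They are all $m$th powers, or $p$ is good and all their valuations are divisible by $m$.
\item If $v\in\cT$, the ramification index of $p$ is divisible by $q$.
\end{itemize}
For units on a curve this is an open condition on $\bar k_v$-points, by Krasner's lemma. By construction every branch of $D$ is harmless for $(g_j)$, except those in the discs $\Delta_y$ and the marked branch near $\tilde y^*$ for each $y\in Y_1$. We now modify $D$ inside each disc.

Let $y\in Y_0\cup Y_2$. The branches of $D$ in $\Delta_y$ are rational points $p_1,\dots,p_s$ with $\tau(p_i)$ close to $\varpi^{m(i+1)}$. Since $-1$ is an $m$th power in $k_v$, so are the differences $\tau(p_i)-\tau(p_{i'})$. Above $p_i$, exactly one $g_j$ differs from $1$, on exactly one sheet. We say that $i$ \emph{belongs} to this $j$ and this sheet. Its value $u_i$ has valuation $\epsilon_i\in\{1,m-1\}$ modulo $m$. Choose $a_i\in k_v$ very close to $\tau(p_i)$ with $(\tau(p_i)-a_i)^{\epsilon_i}\equiv u_i$ modulo $m$th powers. On each sheet put
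\[
h_j=\prod_i(\tau-a_i)^{\epsilon_i},
\]
the product being over the $i$ which belong to $j$ and to that sheet. Then $h_j\equiv g_j$ modulo $m$th powers above every $p_i$.

Let $p_y$ be the point with $\tau=\varpi^{m+1}$. For $y\in Y_0$, the valuation of $h_j$ above $p_y$ on the sheet of $\tilde y$ is, modulo $m$, the coefficient of $\tilde y$ in the original $R_j$. For $y\in Y_2$ all these valuations are $0$ modulo $m$, so $p_y$ is harmless.

We claim that there is an integral combination $w$ of points which are harmless for $(h_j)$ and satisfy $|\tau|<|\varpi|^2$, such that
\[
\textstyle\sum_ip_i-p_y-w\tag{1.2}
\]
has degree $0$ and its function $\varphi$, as in Lemma 1.2, is an $N$th power at every $a_i$. (This is a form of the Steinberg relation.) The case $s=0$ is trivial. Otherwise, note that the points $\tau=a_i+u$ are harmless when the valuation of $u\in k_v^\times$ is large and divisible by $m$. Use one of them to make the degree $0$. Then each $\varphi(a_i)$ has valuation $1-1\equiv0$ modulo $m$. The difference of two such points near $a_i$ multiplies $\varphi(a_i)$ by an arbitrary element of valuation divisible by $m$, and the other $\varphi(a_{i'})$ by principal units. This proves the claim.

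For $y\in Y_1$ put $h_j=1$. The part of $D$ in $\Delta_y$ consists of $y$ and a divisor close to $(N-1)y$, and the $g_j$ are $m$th powers above it.

By weak approximation we may multiply $g_j$ by an $m$th power on $\wt D$ so that it is close to $h_j$ at the branches in the sheets. By Runge's theorem, applied to the ideal of $\wt D$, it then extends to a regular function $G_j$ on $\wt C$ which is as close to $h_j$ on the sheets as we wish. In particular its zeros in the sheets are close to the $a_i$.

Let $U\subset C$ be the complement of the images of the zeros of all $G_j$. By Lemma 1.2, the divisor (1.2) lies in $N\Cl(U_v)$. Indeed, $\varphi$ is an $N$th power near each $a_i$, and a principal unit on the rest of the residue disc outside $\Delta_y$. Likewise, for $y\in Y_1$ the part of $D$ in $\Delta_y$ lies in $N\Cl(U_v)$. Adding multiples of $N$ to the coefficients of $w$, we may make $w$ effective.

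Define $z_v$ from $D\otimes k_v$ as follows. For $y\in Y_0\cup Y_2$ replace $\sum p_i$ by $p_y+w$, and for $y\in Y_1$ delete the part in $\Delta_y$. Let $U'\to U$ parametrise a $q$th root of $a$ together with $m$th roots of all $G_j$ on the fibres of $\wt C$. Its degree is $qm^{r|G|}$, which divides $N$, and points which lift to $U'$ are harmless. Lemma 1.3, with $z=D$, gives a closed point $d$. Its branches are all harmless for $(G_j)$, except for one rational branch $d_y$ in the residue disc of each $y\in Y_0\cup Y_1$. This proves (ii).

\smallskip
\emph{Step 6. The map $\rho$.} For $\chi\in H^1_{\rm nr}(\tilde d,\Z/m)$ and a point $x$ in the residue disc of a lift of $y\in Y_0\cup Y_1$, let $\chi(x)$ be the value of $\chi$ at the Frobenius of the lift of $d_y$ in that disc. Apply the reciprocity law to $\chi$ and $G_j|_{\tilde d}$. Harmless branches contribute nothing, and the archimedean places are complex. We obtain $\chi(R_j)=0$ for all $j$.

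Thus $x\mapsto\chi(x)$, on $(\Z/m)[\wt Y_0]$, factors through a character $\rho(\chi)$ of $\Pi$. The map $\rho$ is $G$-equivariant and satisfies (i). For $y\in Y_1$ and its chosen lift, the relation $\tilde y^*+x$ gives $\chi(\Fr_{\tilde d_y})=\rho(\chi)([\tilde y^*])$. Multiplying by $q$ and using (1.1) proves (iii) for this lift, and equivariance proves it for the others.
\end{proof}

\section{Tate Classes in $H^1$}

In this section $k$ is a number field, $\cA\to C$ is as in \S0, and $V=V_lA$. The letters of \S1 are free again.

\begin{thm}
The map $A(K)\otimes\Q_l\to H^1(C_{\bar k},V)^{G_k}$ is {\bf surjective}.
\end{thm}

The statement depends only on the isogeny factors of $A$. By taking traces, we may replace $k$ by a finite extension and $C$ by any curve dominating it. If $A$ is constant, the statement follows from [Faltings], as in the proof of [Sa\"\i di-Tamagawa], Theorem 4.1.

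So let $A$ be geometrically simple and not isotrivial, of dimension $g$, with $A[l]$ constant. By the Lang-N\'eron theorem $V$ has no geometric invariants, so the target is $H^1(C,V)$. Suppose that $\alpha\in H^1(C,T_lA)$ is not in $A(K)\otimes\Z_l$. An \emph{$\alpha$-covering} is an $N$-covering defined by an integer multiple of $\alpha$, with $N$ a power of $l$. The order of the covering defined by $\alpha\bmod l^i$ tends to infinity with $i$. We shall derive a contradiction.

\subsection*{Choices}
After changing $C$, there is a smooth proper curve $Y\to C$ with a section, whose Jacobian $J$ admits homomorphisms $\cA\to J\to\cA$ with composite a nonzero integer. By [Deligne 2] and [de Jong], 3.6, 5.8 and 8.2, we may assume the following. The curve $\overline C$ has a regular projective model $\cC$ over the integers of $k$. The scheme $\cA$ extends to a semi-abelian scheme over $\cC$. The curve $Y$ extends to a flat projective curve $\mathcal Y\to\cC$ with $\mathcal Y$ regular.

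Shrink $C$ so that it is affine and the following objects exist. The first is a symmetric rigidified line bundle $L$ on $\cA$, with a basis $x_0,x_1,\dots$ of sections giving a projectively normal embedding. We require that $x_0$ vanish nowhere on the zero section, and that $x_1/x_0,\dots,x_g/x_0$ be algebraically independent over $K$. The second is a system $z=(z_1,\dots,z_g)$ of relative coordinates along the zero section.

Choose a closed point $c$ of $C$ whose closure in $\cC$ does not meet that of $\overline C\setminus C$ above $l$. Enlarge $k$ so that $c$ is rational, keeping the models over the old field. Let $t$ be a local parameter at $c$. After shrinking $C$ once more, there is $\theta\in\cO(C)$ with a pole at every point of $\overline C\setminus C$, whose only zero is $c$, of order $\nu$ say.

At every absolute value we give $L$ its canonical metric. It makes the isomorphisms of the theorem of the cube isometries. Along a torsion section, $L$ is trivialised on a finite \'etale cover by a section of norm $1$ at all absolute values.

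\begin{lem}
After multiplying $\alpha$ and $t$ by suitable nonzero constants, the following holds for each $v\mid l$.

{\rm (i)} Every $\alpha$-covering has a section over $\cO_v[[t]][1/l]$.

{\rm (ii)} Let $E/k_v$ be finite, and let $Q\in\cA(\cO_E[[t]][1/l])$ satisfy $Q(0)=0$. Then $Q$ extends to an $\cO_E[[t]]$-point of the semi-abelian scheme.
\end{lem}

\begin{proof}
Put $R=\cO_v[[t]]$. After rescaling $t$ we have a map $\Spec R\to\cC$ which avoids the closure of the boundary fixed before $c$ was chosen, and which sends $\Spec R[1/l]$ into $C$. In this proof $C$ is the curve before the last shrinking.

(i) Let $y$ be a point of $C$ over an $l$-adic field $E$. Up to sign, $\alpha_y$ is the image of $\alpha$ under the boundary map of
\[
0\to V_y\to H^1(C_{\bar E},y;V)\to H^1(C_{\bar E},V)\to0.
\]
The middle term is a subquotient of $H^2(\,\cdot\,,\Q_l(1))$ of the variety obtained by gluing two copies of $\cA^\vee$ along $\cA^\vee_y$. It is therefore de Rham ([Beilinson]). For an abelian variety, the de Rham classes are exactly the Kummer classes ([Bloch-Kato], Example 3.11). Hence every $\alpha$-covering $X$ has an $E$-point above $y$.

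The Leray spectral sequence and the section of $Y$ give an injection $H^1(C,J)\to\Br(Y)$, and likewise after any base change. The class $\beta\in\Br(Y)$ of $X$ thus vanishes at all $l$-adic points of $Y$. We now use [Saito-Sato], Corollary 3.2.3. It concerns the complement of a horizontal divisor in a proper flat scheme over an $l$-adic integer ring, this complement being regular and, in our case, of dimension $3$. It states that a Brauer class on the generic fibre which vanishes at all closed points extends to the complement. So $\beta$ gives a class on $\mathcal Y_R$, which is represented by an Azumaya algebra by Gabber's theorem.

This algebra splits on the closed fibre, a proper curve over a finite field. The splitting lifts to all thickenings since coherent $H^2$ vanishes, and it algebraises by Grothendieck's existence theorem. So $X$ dies in $H^1(R[1/l],J)$. It remains to multiply $\alpha$ by the composite $\cA\to J\to\cA$.

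(ii) Some multiple $eQ$, with $e>0$, extends over the generic point of the special fibre, by the N\'eron property. It then extends over $\cO_E[[t]]$ by Weil's extension theorem. Its inverse image under $[e]$ is quasi-finite and separated. The connected component containing the origin of the closed fibre is thus finite over $\cO_E[[t]]$. This component contains $Q(0)$, hence $Q$, and $Q$ extends by normality.
\end{proof}

Let $a(t,z)$ be the point of $\cA_t$ near $0$ with coordinates $z$.

\begin{lem}
There are $\rho_v\in(0,1]$, equal to $1$ for almost all finite $v$, with the following property. For every $\alpha$-covering $X$ and every $x\in X_c(\bar k_v)$ there is an analytic section $\sigma$ of $X$ through $x$ over $|t|<\rho_v$ such that all the points
\[
\pi(\sigma(t)+a(t,z)),\qquad|t|,|z|<\rho_v,
\]
lie in one residue class of the ambient projective space.
\end{lem}

\begin{proof}
As $\cA$ is smooth and proper, the implicit function theorem extends each $P\in\cA_c(\bar k_v)$ to a section $P(t)$, lying in one residue class, on a disc of radius independent of $P$. Translation by a small enough subgroup neighbourhood of the zero section preserves residue classes. For almost all $v$ the radii may be taken to be $1$.

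Let $v\nmid l$. A Galois \'etale cover of a disc of $l$-power degree splits over $\bar k_v$. So $(\pi x)(t)$ lifts to a section $\sigma$ through $x$.

Let $v\mid l$. Rescale $t$ so that all $P(t)$ converge on the closed unit disc. Take a section $s$ from Lemma 2.2 (i), and put $\sigma=s+(x-s(0))(t)$. Then $Q=\pi\sigma-(\pi x)(t)$ vanishes at $t=0$. By Lemma 2.2 (ii) it is uniformly close to the zero section on a small disc.
\end{proof}

Let $X$ be an $\alpha$-covering of level $N$. Choose $m_0$ and $N^{2g}$ sections $e_i$ of $\pi^*L^{m_0}$ which are linearly independent over the function field of $A$. Let $\lambda$ be a positive integer, $M$ a large multiple of $2N^2$, and $m=\lambda M/N^2$. The sections
\[
e_i\cdot\pi^*(x_0^{i_0}\cdots x_g^{i_g})\cdot\theta^{b},\qquad i_0+\dots+i_g=m,\quad0\le b\le M,\tag{2.1}
\]
are linearly independent over $k$, and there are at least $\lambda^gM^{g+1}/g!$ of them.

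Put $\mathbb A=\cA\times_k\cA$, an abelian scheme over $C\times C$, and $\mathbb L=L\boxtimes L$. On the finite \'etale cover $\pi^{-1}(0)$ of $C$ we may identify $X$ with $\cA$ and $\pi$ with $[N]$. External products of two sections (2.1) then become sections of $\mathbb L^j$, where $j=N^2(m+m_0)\le2\lambda M$.

We choose parameters in the order $s,\lambda,R,X,M$. The symbols $B$ and $B_v$ denote constants independent of $R$, $X$ and $M$, with $B_v=1$ for almost all $v$. Factors which depend on $X$ but not on $M$, and which are trivial for almost all $v$, are omitted, since $M\to\infty$ last. The \emph{basic region} of $C$ is $|t|<\rho_v$ at a finite place and $|\theta|\le1$ at an infinite place. Above it the sections (2.1) have norm at most $B_v^M$.

\begin{lem}
For every integer $s>0$ there is $\lambda$ with the following property. For all $X$ and all large $M$, some nonzero linear combination $F$ of external products of sections {\rm (2.1)}, with integer coefficients bounded by $e^{BM}$, vanishes to order at least $sM$ on $X\times_kX$ along the diagonal of $X_c\times X_c$.
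\end{lem}

\begin{proof}
Filter functions by their order along this diagonal, and refine the filtration by monomials in $t_1,t_2,z$, with lowest degree in $t_1,t_2$ first. There are at most $(sM)^{g+2}$ steps of order less than $sM$. At each step the leading coefficient is a section of $\pi^*L^{2(m+m_0)}$ on $X_c$. These sections form a space of dimension at most $\gamma(\lambda M)^g$, with $\gamma$ depending only on $L$.

Suppose that the coefficients of $F$ are bounded by $e^{HM}$. Then its leading coefficient has sup norm at most $B_v^M$ at finite places and $B_v^Me^{HM}$ at infinite places. At a finite place, this is Cauchy's inequality for $F(\sigma(t_1)+a(t_1,z),\sigma(t_2))$, with $\sigma$ from Lemma 2.3. Indeed, one $x_i$ then trivialises $\pi^*L$, with norm bounded above and below. At an infinite place, identify $X$ with $\cA$ over a small disc, and use Cauchy's inequality for $\mathbb L^j$ on finitely many fixed charts.

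A nonzero section on $X_c$ is nonzero at some point above a torsion point of $\cA_c$. By the product formula at this point, a nonzero section satisfying the bounds at finite places has sup norm at least $e^{-BM}$ at some infinite place. By a packing argument, each step has at most
\[
\exp\bigl((H+B)M\,[k:\Q]\,\gamma(\lambda M)^g\bigr)
\]
possible leading coefficients. Apply this to differences of combinations with coefficients in $[0,e^{HM}]$. Such combinations then have at most
\[
\exp\bigl((H+B)[k:\Q]\,\gamma\,s^{g+2}\lambda^gM^{2g+3}\bigr)
\]
distinct jets of order less than $sM$. But there are at least $\exp(H\lambda^{2g}M^{2g+3}/g!^2)$ combinations. Choose $\lambda^g>2g!^2[k:\Q]\gamma s^{g+2}$, and then $H=B$. Two combinations have the same jet, and we take their difference.
\end{proof}

\begin{lem}
Fix $\lambda$. If the order of $X$ is large enough and $M$ is large, then $F$ has multiplicity at most $M/2$ at every point of the geometric generic fibre of $X\times X\to C\times C$.
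\end{lem}

\begin{proof}
Work over an algebraic closure of $K_2=k(C\times C)$. Put $T=\lfloor M/4g\rfloor$, and let $Z_i$ be the locus where $F$ has multiplicity greater than $iT$. Suppose that $Z_{2g}\ne\emptyset$. Then $\dim Z_i=\dim Z_{i+1}=e$ for some $i<2g$ and some $e<2g$. Let $W$ be the $e$-dimensional part of $Z_{i+1}$. It is a subvariety of $X\times X$ defined over $K_2$.

Let $y$ be one of the coordinates $x_a\boxtimes x_b$. The function $F(p+u)\,y(p-u)^j$ is a section of $\mathbb L^{2j}\boxtimes\mathbb L^{2j}$. Divide it by $(x_0\boxtimes x_0)(u)^{2j}$ and expand in the coordinates of $u$ at $0$. The coefficients $D_y^\beta F$ are sections of $\mathbb L^{2j}$. Locally they are obtained from $F$ by differential operators of order $|\beta|$. Those with $|\beta|\le n$ cut out the locus of multiplicity greater than $n$.

In particular, those with $|\beta|\le iT$ cut out $Z_i$ and have multiplicity at least $T$ along $W$. Intersecting $2g-e$ general combinations of them gives
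\[
T^{2g-e}\deg W\le(2j)^{2g-e}\deg\mathbb A.
\]
So $\deg W$ is bounded in terms of $\lambda$.

Fix a geometrically irreducible curve $\Gamma\subset\mathbb A$ over $K_2$ such that $\Gamma-\Gamma$ generates $\mathbb A$. Adding $\Gamma$ to a proper irreducible subvariety raises its dimension by one. Adding it $2g-1-e$ times to $W$ gives a nonzero effective divisor $\Theta$ on $X\times X$ over $K_2$, of bounded degree.

The map $x\mapsto\cO((\Theta-x)-(x-\Theta))$ from $X\times X$ to $\mathbb A^\vee$ is defined over $K_2$. It is equivariant for the nonzero homomorphism $2\phi_\Theta:\mathbb A\to\mathbb A^\vee$. The two factors of $\mathbb A$ are simple, and they are not isogenous because $A$ is not isotrivial. So $\phi_\Theta$ is diagonal, and on one factor it is an isogeny. Its degree there is bounded, by the Hodge index inequality. The fibre over $0$ in that factor is a nonempty finite subscheme of $X_{K_2}$ of bounded degree. Since $C(k)\neq\emptyset$, the map $H^1(K,A)\to H^1(K_2,A)$ is injective. Hence the order of $X$ is bounded.
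\end{proof}

Fix an embedding $k\subset\CC$.

\begin{lem}
There is $s$ such that, for every large $R$, there are $\alpha$-coverings $X$ of arbitrarily large order with the following property. Let $F$ be as in Lemma 2.4. On each complex fibre of $X\times X$ with $|\theta_1|,|\theta_2|\le1$ we can write $F=F'+F''$, where $F'$ has multiplicity at least $M$ at some point and $\sup\|F''\|\le e^{BM}R^{-M}$.
\end{lem}

\begin{proof}
Put $\Omega_R=\{|\theta|\le R^\nu\}$, a compact subset of $C(\CC)$. The curvature form $\omega$ of $L$ is invariant under translation by torsion sections, and $[n]^*\omega=n^2\omega$. Hence its pull-back by $\exp:C(\CC)\times\CC^g\to\cA(\CC)$ is homogeneous of degree $2$ under real scaling of $\zeta\in\CC^g$. This pull-back is expressed through the Hodge metric and the Gauss-Manin connection, so it has polynomial growth at the boundary of $C$ ([Schmid]).

Let $\psi_0=|\zeta|^2+\sum|u_i|^2$, where the $u_i$ generate $\cO(C)$. On $\Omega_R\times\{|\zeta|\le1\}$ we have $\exp^*\omega\le R^{\kappa_1}dd^c\psi_0$ and $\psi_0\le R^{\kappa_2}$, for fixed $\kappa_1,\kappa_2$ and large $R$. Choose an integer $\kappa>(\kappa_1+\kappa_2)/2$, and put $\psi=R^{-\kappa_2}\psi_0$. Then $0\le\psi\le1$, and the pull-back of $\omega$ by $\exp(R^{-\kappa}\zeta)$ is strictly less than $dd^c\psi$. Put $s=2\nu+\kappa+2$.

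Let $\Lambda$ be the homology local system of $\cA(\CC)$. The class $\alpha\bmod l^i$ is given by a cocycle of the free group $\pi_1(C(\CC))$ with values in $l^{-i}\Lambda/\Lambda\subset\Lambda_{\mathbb R}/\Lambda$. Such cocycles lie in a compact torus. Taking differences along a convergent subsequence, we obtain $\alpha$-coverings $X$ of arbitrarily large order whose cocycle lifts to an arbitrarily small $\Lambda_{\mathbb R}$-valued cocycle.

Since $C(\CC)$ is Stein, each real cocycle is the monodromy of a multivalued holomorphic section $\eta$ of the Lie bundle, and we may take $\eta$ linear in the cocycle. Then $\sigma=\exp\eta$ is a single-valued holomorphic section of $X$. For a small enough cocycle, the pull-back of $\omega$ by
\[
\Psi(t,\zeta)=\sigma(t)+\exp(R^{-\kappa}\zeta)
\]
is still less than $dd^c\psi$, by compactness.

Consequently $u=\log\|F\circ(\Psi\times\Psi)\|+j(\psi_1+\psi_2)$ is plurisubharmonic on $(\Omega_R\times\{|\zeta|\le1\})^2$. It is at most $BM+2\nu M\log R$. Here the norms of the $x_i$ over $\Omega_R$ are absorbed, because $m=\lambda M/N^2$ and $N$ is as large as we wish. At $(c,0,c,0)$ the section $F\circ(\Psi\times\Psi)$ vanishes to order at least $sM$. Apply the maximum principle on the curves $\theta_i=w^\nu\theta_i^0$, $\zeta_i=w\zeta_i^0$, $|w|\le1$. It gives
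\[
u\le BM+(2\nu-s)M\log R\qquad\text{for }|\theta_i|\le1,\ |\zeta_i|\le1/R.
\]

This is a bound on a polydisc of radius $R^{-\kappa-1}$ around $(\sigma(t_1),\sigma(t_2))$ in the fibre. By Cauchy's inequality the Taylor coefficients of $F$ of order less than $M$ at that point are at most $e^{BM}R^{-M}$. Take $2g$ affine coordinates of the embedding of $\mathbb A$ which are local coordinates there, uniformly by compactness. Let $F''$ be the Taylor polynomial of $F$ of degree less than $M$ in these coordinates, homogenised to degree $j$.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
Take $s$ from Lemma 2.6 and $\lambda$ from Lemma 2.4. For a large $R$, take $X$ satisfying Lemmas 2.5 and 2.6. The sections $D_y^\beta F$ with $|\beta|\le M/2$ have no common zero on the generic fibre. Put $j'=2j(2g+2)$. Ample line bundles on an abelian variety are acyclic, so the Koszul complex of $2g+1$ general combinations shows that these sections generate $H^0(\mathbb L^{j'})$.

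Choose a basis $G_1,\dots,G_r$ of this space consisting of products of monomials with sections $D_y^\beta F$. Here $r\le BM^{2g}$. Choose torsion points $P_1,\dots,P_r$ such that
\[
\mathcal D=\det(G_a(P_b))\ne0.
\]
Using trivialisations of norm $1$, we regard $\mathcal D$ as a regular function on a connected finite \'etale cover of $C\times C$, of degree $d$ say. Let $f\neq0$ be its norm to $C\times C$.

Cauchy's inequality in the fibres gives $\|G_a\|\le B_v^M$ above the basic regions. So $|f|\le B_v^{dMr}$ there. The same estimate, at the valuations of the boundary divisors of $C\times C$, bounds the pole orders of $f$ by $BdMr$. Hence $f$ vanishes to order at most $BdMr$ at $(c,c)$.

At our fixed embedding, the decomposition in Lemma 2.6 gives $G_a=G_a'+G_a''$. Here $\|G''_a\|\le e^{BM}R^{-M}$, and all the $G'_a$ vanish to order at least $M/2$ at one point. The $G'_a$ therefore span a subspace of codimension at least $M^{2g}/B$. Expanding the determinant gives
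\[
|f|\le e^{BdMr}R^{-dMr/B}\qquad\text{for }|\theta_1|,|\theta_2|\le1.
\]
Now apply Cauchy's inequality at all places, and then the product formula, to a nonzero Taylor coefficient of $f$ of lowest order at $(c,c)$. We get $0\le dMr\,(B-B^{-1}\log R)$. This is false for large $R$.
\end{proof}

\section{The Number Field Case}

Let $k$ be a number field. Let $\phi:\cA\to A_0\times C$ be the map to the $K/k$-image of $A$. For a nonzero reduced effective divisor $Z$ on $C$ and $t\in H^1(C,T_lA)$, put
\[
\Nm_Z(t)=\operatorname{cores}_{Z/k}\phi(t|_Z)\in H^1(k,T_lA_0).
\]

\begin{lem}
If a nonzero multiple of $\Nm_Z(t)$ lies in $A_0(k)\otimes\Z_l$, then $t\in A(K)\otimes\Z_l$.
\end{lem}

\begin{proof}
The quotient $H^1(C,T_lA)/(A(K)\otimes\Z_l)$ is torsion-free, so we may work over $\Q_l$. The geometric invariants of $V_lA$ are the rational Tate module of the $K/k$-trace, which $\phi$ identifies with $V_lA_0$. By Theorem 2.1, $t$ is the sum of an element of $A(K)\otimes\Q_l$ and a class $t_0\in H^1(k,V_lA_0)$. Since $\Nm_Z(t_0)=\deg(Z)\,t_0$, we get $t_0\in A_0(k)\otimes\Q_l$.
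\end{proof}

\begin{thm}
Theorem B holds when $k$ is a number field.
\end{thm}

\begin{proof}
We may shrink $C$, so it suffices to find one closed point. Assume that $A\neq0$, and let $n$ be an even integer which kills $\Phi$. Put $\Lambda=\prod_{l\mid n}\Z_l$ and $T=\prod_{l\mid n}T_lA$.

Lift the elements of $\Phi$ to $H^1(C,A[n])$. Let $C'\to C$ be a connected Galois \'etale cover which trivialises $A[n]$ and these lifts. Each element of $\Phi$ is then given by a cocycle of $\Gal(C'/C)$ with values in $\cA(C')[n]$. Let $k'$ be the field of constants of $C'$. From now on $\phi$ and $A_0$ refer to $C'/k'$.

Fix a closed point $c_0$ of $C$, with inverse image $Z$ in $C'$. Choose $S$ and $\cC$ as in \S1, with $n$ invertible. We require that $\cA$ extend to an abelian scheme over $\cC$, that $C'$ extend to an \'etale cover $\cC'$, and that $A_0$ have good reduction outside $S$.

The image of $\pi_1(C')$ in $\operatorname{Aut}(T)$ is a product of pro-$l$ groups. By [Bogomolov], applied to one fibre, it contains the homotheties $1+n^a\Lambda$ for some $a\ge2$. Let $H\subset\pi_1(C')$ be their inverse image, and let $H_S$ be the image of $H$ in $\pi_1(\cC)$. These groups are normal in $\pi_1(C)$ and $\pi_1(\cC)$, respectively.

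\smallskip
\emph{Step 1. The points $d_\nu$.} For $\nu\ge a$ put $q=n^\nu$ and $m=q^2$. Let $\wt C$ be the smallest cover of $C'$ which trivialises $A[m]$ and $\mu_{2m}$. Let $k_\nu$ be the smallest Galois extension of $k$ which splits $A_0[m]$ and the inverse image of $c_0$ in $\wt C$. Let $k_\nu^+$ be the maximal abelian extension of $k_\nu$ of exponent dividing $m$ unramified outside $S$. Choose a finite set $\cT$ of places outside $S$, split in $k_\nu$, such that every element of $\Gal(k_\nu^+/k_\nu)$ is the Frobenius of a place above $\cT$.

Proposition 1.1 gives a closed point $d=d_\nu$ and a map $\rho$. We tensor $\rho$ with $A[m]$, which is constant on $\wt C$. It is enough to show that an element $X\in\Phi$ which is trivial at $d_\nu$ for infinitely many $\nu$ is zero. Let $(\alpha_\sigma)$ be its cocycle.

\smallskip
\emph{Step 2. A class on the curve.} For such a $\nu$, let $d'$ be the inverse image of $d$ in $C'$. There is $s\in\cA(d')$ with $\sigma s-s=\alpha_\sigma$. Its Kummer class modulo $m$ on $\tilde d$ is unramified at the good branches. Put $u_\nu=\rho(\delta s)\in H^1(\wt C,A[m])$. By equivariance and Proposition 1.1 (i), it is a solution of
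\[
\sigma u-u=\delta(\alpha_\sigma)\qquad(\sigma\in\pi_1(C)).\tag{3.1}
\]

Put $\wt H=H\cap\pi_1(\wt C)$. A homothety acts on roots of unity by its square, so
\[
H/\wt H=(1+n^a\Lambda)/(1+m\Lambda).
\]
The module $A[m]$ is cohomologically trivial for this cyclic group: as $4\mid n^a$, the invariants and the image of the norm are both $A[n^a]$. Restriction is therefore an isomorphism $H^1(H,A[m])\to H^1(\wt H,A[m])^H$.

Extend $u_\nu|_{\wt H}$ to $H$ by this isomorphism, and apply $q:A[m]\to A[q]$. By (1.1), the result $t_\nu$ belongs to $H^1(H_S,A[q])$. It satisfies (3.1).

For fixed $\mu$, equation (3.1) has finitely many solutions in $H^1(H_S,A[n^\mu])$. Indeed, their differences are $\pi_1(\cC)$-invariant, and both $H^1(\pi_1(\cC),A[n^\mu])$ and $H^2(\pi_1(\cC)/H_S,A[n^\mu]^{H_S})$ are finite. For the second group, note that $\pi_1(\cC)/H_S$ has an open subgroup which is a finite product of $l$-adic analytic groups. So a subsequence of $(t_\nu)$ converges to a solution $t\in H^1(H_S,T)$.

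This solution is invariant under $\pi_1(\cC')$. Since $T^{H_S}=0$, it extends uniquely to a class $t\in H^1(\cC',T)$, which still satisfies (3.1).

\smallskip
\emph{Step 3. The constant part of $t$.} Put $P_\nu=\operatorname{Tr}_{d'/k'}\phi(s)\in A_0(k')$. We claim that
\[
\delta(P_\nu)=\sum_y\phi\bigl(y^*(qu_\nu)\bigr)\quad\text{in }\Hom(G_{k_\nu},A_0[q]).\tag{3.2}
\]
Here $y$ runs over the $k_\nu$-points of the $k'$-scheme $Z$, each lifted to $\wt C$. The lift does not matter, since $u_\nu$ is invariant under $\Gal(\wt C/C')$.

Both sides of (3.2) factor through $\Gal(k_\nu^+/k_\nu)$, by (1.1). So it suffices to compare them at the Frobenius of an embedding $k_\nu\to k_v$ with $v\in\cT$. In $A_0(k_v)$, the point $P_\nu$ is the sum of the traces of $\phi(s)$ from the branches of $d'$. If a branch has ramification index divisible by $q$, its trace is divisible by $q$, as one sees on the reduction. By Proposition 1.1 (ii), the remaining branches correspond bijectively to the points $y$. Now Proposition 1.1 (iii) gives (3.2).

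Pass to a subsequence along which $P_\nu$ converges to some $P\in A_0(k')\otimes\Lambda$. Put $k_\infty=\bigcup k_\nu$. Each $y$ maps $G_{k_\infty}$ into $\wt H$ for every $\nu$. In the limit, (3.2) shows that $\Nm_Z(t)-\delta(P)$ vanishes on $G_{k_\infty}$. So it comes from the cohomology of $\Gal(k_\infty/k')$.

Over a finite extension of $k'$, the field $k_\infty$ is generated by the $n$-primary torsion of an abelian variety having $A_0$ as a factor. By [Bogomolov], an open subgroup of $\Gal(k_\infty/k')$ has a central element which acts on each $T_lA_0$, $l\mid n$, by a scalar different from $1$. Hence $\Nm_Z(t)-\delta(P)$ is torsion.

By Lemma 3.1, $t\in\cA(C')\otimes\Lambda$. Then (3.1) says that $X$ dies in
\[
H^1(\Gal(C'/C),\cA(C'))\otimes\Lambda.
\]
Since $nX=0$, we conclude that $X=0$.
\end{proof}

\begin{cor}
Corollary C holds.
\end{cor}

\begin{proof}
By Theorem 3.2 it suffices to show that, for each $l$, the $l$-primary part $\Phi_l$ of the kernel of specialisation at $c_1$ is finite.

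The map $H^1(C,A[l])\to H^1(k(c_1),\cA_{c_1}[l])$ has finite kernel ([Sa\"\i di-Tamagawa], proof of Proposition 1.8). As $\cA_{c_1}(k(c_1))/l$ is finite, so is $\Phi_l[l]$. An element of $T_l\Phi_l$ lifts to a class $t\in H^1(C,T_lA)$ with $t|_{c_1}\in\cA_{c_1}(k(c_1))\otimes\Z_l$. Lemma 3.1 with $Z=c_1$ gives $T_l\Phi_l=0$. So $\Phi_l$ is finite.
\end{proof}

\section{Finitely Generated Fields}

\begin{prop}
Let $W$ be a smooth, affine, geometrically connected variety of dimension at least $2$ over a number field $F$, and let $\cA$ be an abelian scheme over $W$. There is a smooth geometrically connected curve $D\subset W$ over $F$ on which every $N$-covering of $\cA$ without a section remains without a section.
\end{prop}

\begin{proof}
Embed $W$ in affine space, and consider the family of its intersections with $\dim W-1$ affine hyperplanes. The total space is an affine space bundle over $W$. Over a dense open subset $U$ of the parameter space we get a family $\mathcal D\to U$ of smooth geometrically connected curves. After shrinking $U$, it is topologically locally trivial and has a finite \'etale multisection. By the Lefschetz theorem, the fundamental group of each complex fibre surjects onto that of $W(\CC)$.

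By [Serre], 10.6, there is a fibre $D$ over a point of $U(F)$ such that $G_F$ and $\pi_1(U)$ have the same image on $H^1(D_{\bar F},V_lA)$. We claim that $\cA(W)\to\cA(D)$ is surjective.

Let $\Lambda$ be the rational homology local system of $\cA$, and let $P\in\cA(D)$. The class of $P$ in $H^1(D(\CC),\Lambda)$ is invariant under $\pi_1(U(\CC))$. It therefore comes from $H^1(\mathcal D(\CC),\Lambda)$. Indeed, the invariant part $\Lambda_0$ is a direct summand of $\Lambda$ ([Deligne 1], 4.2.6). So the multisection shows that $H^2(U,\Lambda_0)\to H^2(\mathcal D,\Lambda)$ is injective, and the Leray differential vanishes.

Regard $P$ as a line bundle on $\cA^\vee_D$. Its Chern class then comes from $H^2(\cA^\vee_{\mathcal D},\Q(1))$. By strictness of weights and semisimplicity of polarisable Hodge structures, it comes from a Hodge class on a smooth compactification. By the Lefschetz $(1,1)$ theorem, a multiple of it comes from a line bundle. This line bundle is algebraically trivial on the fibres, so it defines a section $Q\in\cA(\mathcal D_\CC)=\cA(W_\CC)$.

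For some $r>0$ the section $Q|_D-rP$ has trivial class. A multiple of it is then infinitely divisible, so a multiple lies in the constant part, by the Lang-N\'eron theorem. The constant parts over $D_\CC$ and $W_\CC$ coincide, since both have homology $\Lambda_0$ ([Deligne 1], 4.1.3). Hence a multiple of $P$ extends to $W_\CC$. Specialising to a finite extension of $F$ and taking the trace, we find that a multiple of $P$ extends to $W$.

Since $\pi_1(D)\to\pi_1(W)$ is surjective, every section over $D$ of a finite \'etale $W$-scheme extends to $W$. In particular $P$ itself extends, which proves the claim.

Finally, let $\pi:X\to\cA$ be an $N$-covering with a section $x$ over $D$. Extend $\pi x$ to $P\in\cA(W)$. Then $x$ is a section over $D$ of the finite \'etale scheme $\pi^{-1}(P)$, so it extends to $W$.
\end{proof}

\begin{thm}
Theorems A and B hold for every field $k$ finitely generated over $\Q$.
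\end{thm}

\begin{proof}
For Theorem B we may assume, by Theorem 3.2, that $k$ is transcendental over $\Q$. Again it suffices to find one point. Let $F$ be the algebraic closure of $\Q$ in $k$. Spread out $C\to\Spec k$, after shrinking, to a smooth relative curve $W\to W_0$ between smooth affine $F$-varieties, in such a way that $\cA$ and coverings representing the elements of $\Phi$ extend to $W$.

Proposition 4.1 and Theorem 3.2 give a closed point $\xi$ of $W$ at which all nonzero elements of $\Phi$ are nontrivial. Choose a function on $W$ which is a local parameter at $\xi$ on the fibre through $\xi$. Near $\xi$ its zero locus is \'etale over $W_0$, and the generic point of this locus is a closed point $c$ of $C$. A proper scheme over a regular local ring which has a generic section has a point over the residue field. So a torsor trivial at $c$ is trivial at $\xi$, and $\Phi$ injects at $c$.

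For Theorem A, spread out $X\in\Sha(A,C)$ to a torsor over an open subset of $C$. By properness it is trivial at every closed point of this subset. Theorem B, applied to the finite group generated by $X$, gives $X=0$.
\end{proof}

\begin{cor}
Corollary D holds.
\end{cor}

\begin{proof}
The $N$-Selmer group is an extension of $\Sha(A,C)[N]$ by $A(K)/N$. This gives the first two assertions. The third follows from Theorem A and [Sa\"\i di-Tamagawa], Proposition G, which deduces it from the finiteness of $\Sha(A,C)[l^\infty]$ for one prime $l$.
\end{proof}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

[Andr\'e] Andr\'e, Y., Pour une th\'eorie inconditionnelle des motifs, Publ. Math. IH\'ES, 83 (1996).

[Beilinson] Beilinson, A., $p$-adic periods and derived de Rham cohomology, J. Amer. Math. Soc., 25 (2012).

[Bloch-Kato] Bloch, S., Kato, K., $L$-functions and Tamagawa numbers of motives, in The Grothendieck Festschrift I, Birkh\"auser, 1990.

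[Bogomolov] Bogomolov, F., Sur l'alg\'ebricit\'e des repr\'esentations $l$-adiques, C. R. Acad. Sci. Paris, 290 (1980).

[Bost] Bost, J.-B., Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES, 93 (2001).

[Bresciani] Bresciani, G., On the section conjecture over fields of finite type, arXiv:1911.03234.

[Chudnovsky-Chudnovsky] Chudnovsky, D. V., Chudnovsky, G. V., Pad\'e approximations and Diophantine geometry, Proc. Nat. Acad. Sci. USA, 82 (1985).

[de Jong] de Jong, A. J., Smoothness, semi-stability and alterations, Publ. Math. IH\'ES, 83 (1996).

[Deligne 1] Deligne, P., Th\'eorie de Hodge II, Publ. Math. IH\'ES, 40 (1971).

[Deligne 2] Deligne, P., Le lemme de Gabber, Ast\'erisque, 127 (1985).

[Faltings] Faltings, G., Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, Invent. Math., 73 (1983).

[Graber et al.\ 1] Graber, T., Harris, J., Mazur, B., Starr, J., Rational connectivity and sections of families over curves, Ann. Sci. \'Ec. Norm. Sup., 38 (2005).

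[Graber et al.\ 2] Graber, T., Harris, J., Mazur, B., Starr, J., Jumps in Mordell-Weil rank and arithmetic surjectivity, in Arithmetic of Higher-Dimensional Algebraic Varieties, Birkh\"auser, 2004.

[Harari-Szamuely] Harari, D., Szamuely, T., On Tate-Shafarevich groups of one-dimensional families of commutative group schemes over number fields, Math. Z., 302 (2022).

[Katz-Lang] Katz, N. M., Lang, S., Finiteness theorems in geometric classfield theory, Enseign. Math., 27 (1981).

[Laurent] Laurent, M., Sur quelques r\'esultats r\'ecents de transcendance, Ast\'erisque, 198--200 (1991).

[Masser-W\"ustholz] Masser, D., W\"ustholz, G., Isogeny estimates for abelian varieties, and finiteness theorems, Ann. of Math., 137 (1993).

[Moret-Bailly] Moret-Bailly, L., Groupes de Picard et probl\`emes de Skolem II, Ann. Sci. \'Ec. Norm. Sup., 22 (1989).

[Philippon] Philippon, P., Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, Bull. Soc. Math. France, 114 (1986).

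[Raynaud] Raynaud, M., Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar, Invent. Math., 116 (1994).

[Sa\"\i di-Tamagawa] Sa\"\i di, M., Tamagawa, A., On the arithmetic of abelian varieties, J. reine angew. Math., 762 (2020); arXiv:1512.00773.

[Saito-Sato] Saito, S., Sato, K., Zero-cycles on varieties over $p$-adic fields and Brauer groups, Ann. Sci. \'Ec. Norm. Sup., 47 (2014); arXiv:0906.2273.

[Schmid] Schmid, W., Variation of Hodge structure: the singularities of the period mapping, Invent. Math., 22 (1973).

[Serre] Serre, J.-P., Lectures on the Mordell-Weil Theorem, second edition, Vieweg, 1990.

[Wiesend] Wiesend, G., Class field theory for arithmetic schemes, Math. Z., 256 (2007).

[Zhang] Zhang, Z., On Tate-Shafarevich groups of one-dimensional families of semi-abelian varieties over global function fields, arXiv:2612.35366.

\endgroup
\end{document}
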